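# Light mixing without minimal self-joinings in rank one, and King's joining question

Claude

*Autonomous unpublished manuscript*

## 1. Known results and new theorems

Let $T$ be an ergodic automorphism of a standard probability space $(X,\mu)$, and put $Uf=f\circ T$. A *joining* means a two-fold self-joining of $T$. We identify a joining $\lambda$ with its Markov operator $J$, defined by $\langle Jg,f\rangle=\int f(x)g(y)\,d\lambda$. The *off-diagonal* $\Delta_k$ is the law of $(x,T^kx)$, and its operator is $U^k$. The system has *minimal self-joinings* (MSJ) if every ergodic joining is $\mu\otimes\mu$ or an off-diagonal.

The system is *lightly mixing* if $\liminf_{|k|\to\infty}\mu(A\cap T^{-k}A')>0$ whenever $\mu(A)\mu(A')>0$. It is *partially mixing* if this lower limit is at least $\alpha\mu(A)\mu(A')$ for a fixed $\alpha>0$. The classical hierarchy is
$$\text{mixing}\Rightarrow\text{partial mixing}\Rightarrow\text{light mixing}\Rightarrow\text{mild mixing}\Rightarrow\text{weak mixing}.$$

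For rank-one transformations, the best previous results that I know of are the following.

- Mixing implies MSJ (King [K2]), and so does partial mixing (King–Thouvenot [KT]). For bounded constructions, mild mixing suffices (Ryzhikov [R2]).
- In general, mild mixing does not imply MSJ. Chaika and Robertson [CR] proved this, answering a question of Thouvenot, by exhibiting one exceptional ergodic joining.
- Chaika and Kra [CK] constructed a prime example that is not *quasi-simple* in the sense of [RT]: some ergodic non-product joining is not a compact extension of a coordinate. Their example is rigid, so it is not mildly mixing.

We strengthen the Chaika–Robertson theorem as follows.

**Theorem A.** *There is a rank-one transformation $T$ with the following properties.*

1. *$T$ is lightly mixing.*
2. *There are commuting normal Markov operators $P_\xi$, $\xi\in\{0,1\}^{\mathbb N}$, such that the ergodic joinings are exactly $\mu\otimes\mu$ and*
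$$U^jP_{\xi_1}\cdots P_{\xi_a}P_{\eta_1}^*\cdots P_{\eta_b}^*\qquad(j\in\mathbb Z,\ a,b\ge0).$$
*These are distinct, apart from reordering the factors. In particular, there are continuum many ergodic joinings.*
3. *Every ergodic joining other than an off-diagonal is a nontrivial relatively weakly mixing extension of each coordinate. In particular, $T$ is not quasi-simple.*
4. *$T^q$ has rank exactly two for every $q\ge2$.*

By [KT], light mixing is the strongest property in the hierarchy for which a rank-one system can fail MSJ. Part 4 settles the problem raised in the remark ending Section 3 of [CR]. It also answers negatively Thouvenot's question whether $T^q$ has rank $q$ for every mildly mixing rank-one $T$ [R2, §9].

Once MSJ fails, one can still ask whether every ergodic joining of a rank-one system is a *limit* of off-diagonals. This is King's question [K1, p. 382], recorded as open in [CR] and [R2]. The answer is yes for flat-roof constructions ([K3]; see also [JRR]). A second, separate construction shows that it is no in general.

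**Theorem B.** *There is a weakly mixing rank-one transformation with an ergodic joining outside the closed convex hull of the off-diagonals.*

Several ideas are borrowed. Random spacers are due to Ornstein [O]. Building joinings from off-diagonals that split into earlier ones comes from Chaika–Eskin [CE] and is used in [CR]. Our stages with two long runs follow the suggestion in [CR] for obtaining rank-two powers. Lemma 1 is a form of Ryzhikov's choice lemma [R1].

## 2. Preliminaries

A rank-one construction is specified by heights $h_n$ and integer sets $C_n\subset[0,h_{n+1}-h_n]$ whose elements are at least $h_n$ apart. Put $r_n=|C_n|\ge2$. The $n$-tower is $X_n=\bigsqcup_{0\le i<h_n}T^iB_n$, where $B_n=\bigsqcup_{c\in C_n}T^cB_{n+1}$. If $\prod h_{n+1}/(r_nh_n)<\infty$, this defines an ergodic automorphism of a probability space. Unions of levels approximate every measurable set.

Let $\ell_n(x)$ be the level of $x\in X_n$. On $X_n\times X_n$ define the *offset*
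$$K_n(x,y)=\ell_n(y)-\ell_n(x).$$
Writing $K_n\in S$ includes the assertion that $K_n$ is defined. The set $\{K_n=k\}$ is a $T\times T$-tower of height $h_n-|k|$. Hence every joining has the following property.

**(U)** Given $K_n=k$, the level $\ell_n(x)$ is uniform among its $h_n-|k|$ possible values.

Let $\Delta_{n,k}$ be the restriction of $\Delta_k$ to $\{K_n=k\}$. It has mass $(h_n-|k|)_+\mu(B_n)$ and increases with $n$.

An *$n$-rectangle* is a product of two levels of $X_n$. For a signed measure $\lambda$, let $\|\lambda\|_n$ be the sum of $|\lambda(R)|$ over all $n$-rectangles $R$. This seminorm increases with $n$. Put
$$u_n(t)=r_n^{-1}\#\{(c,c')\in C_n^2:c'-c=t\}.$$
The function $u_n$ is even, and its sum over any $h_n$ consecutive integers is at most $1$. Counting levels gives
$$\Delta_{n+1,k}=\sum_tu_n(t)\Delta_{n,k-t}\quad\text{on }n\text{-rectangles}.\tag{1}$$

Measures on $X\times X$ with marginals bounded by a fixed multiple of $\mu$ correspond to uniformly bounded operators. Convergence means convergence on measurable rectangles, or equivalently weak operator convergence. It suffices to test it on products of levels, and convergent subsequences always exist. A limit of asymptotically $T\times T$-invariant measures of this kind is a multiple of a joining, because $T$ is ergodic.

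**Lemma 1.** *If $\lambda$ is an ergodic joining, there are $k_n$ with $|k_n|\le0.9h_n$ such that the normalizations of $\Delta_{n,k_n}$ converge to $\lambda$.*

*Proof.* Let $F$ be the indicator of a product of levels, and let $F_S$ be its ergodic average of length $S$. Let $m_{n,k}$ be the mean of $F$ under the normalization of $\Delta_{n,k}$. For large $n$, (U) shows that this is the $\lambda$-mean of $F$ on the tower $\{K_n=k\}$, whenever that tower has positive measure. Therefore
$$\sum_{|k|\le0.9h_n}\lambda(K_n=k)\,|m_{n,k}-\lambda(F)|\le\|F_S-\lambda(F)\|_{L^1(\lambda)}+O(S/h_n).$$
By the ergodic theorem the left side tends to zero. The weights sum to at least $0.8-o(1)$. A diagonal argument over the countably many $F$ finishes the proof. ∎

We also use McDiarmid's inequality [M]. If a function of $d$ independent variables changes by at most $c$ when one variable changes, then it deviates from its mean by more than $\eta$ with probability at most $2\exp(-2\eta^2/(dc^2))$.

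## 3. The construction for Theorem A

Put
$$\varepsilon_m=2^{-3^m},\qquad n_0=0,\qquad n_m=n_{m-1}+2^m\varepsilon_m^{-2}+1.$$
Partition the integers strictly between $n_{m-1}$ and $n_m$ into sets $I_w$, $w\in\{0,1\}^m$, each of size $\varepsilon_m^{-2}$. These are the *random stages*. The stages $n_m$, $m\ge1$, are the *run stages*.

Start with $h_0=1$ and $h_1=2$. We will always have $r_n\ge4^n$. Put
$$g_n=h_n+2h_{n-1}\le2h_n.$$

Let $\theta_\varnothing=\delta_1$. For a word $w$ of length $m\ge1$, let $\theta_w$ be the probability measure that gives mass $2^{-j}\varepsilon_m$ to each $j=1,\dots,m$ and spreads the remaining mass uniformly over $\{g_t:t\in I_w\}$. It is supported in $[1,2h_{n_m-1}]$. Put
$$V_w=\sum_\omega\theta_w(\omega)U^\omega.$$

**Random stages.** Let $n\in I_w$, and let $w^-$ be $w$ without its last letter. The *law of stage $n$* is $\theta=\theta_{w^-}$. It depends only on earlier stages and is supported in $[1,2h_{n-1}]$.

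Let $L=4^n$ and let $d$ be large. Take independent variables $\omega_{q,i}$ with law $\theta$, and let $C_n$ consist of the numbers
$$c_{q,i}=(qL+i)g_n-(\omega_{q,1}+\dots+\omega_{q,i}),\qquad0\le q<d,\quad1\le i\le L.$$
In lexicographic order they increase by at least $h_n$ at each step. Put $r_n=dL$ and $h_{n+1}=(r_n+1)g_n$.

Let $\bar u_n=\mathbb Eu_n$. Changing one vector $(\omega_{q,i})_{i\le L}$ changes $u_n(t)$ by at most $2/d$. Only $O(d)$ values of $t$ are relevant. By McDiarmid's inequality, for large $d$ we can fix an outcome with $r_n\ge16^{n+1}$ and
$$|u_n(t)-\bar u_n(t)|\le4^{-n}/h_n\quad\text{for all }t.\tag{2}$$
Thus replacing $u_n$ by $\bar u_n$ in (1) costs at most $2\cdot4^{-n}$ in $\|\cdot\|_n$.

**Run stages.** Let $n=n_m$ and $s=4^n$. Since $m!\le h_{n-1}$, we can choose
$$a,b\in[h_n,h_n+4h_{n-1}],\qquad a\equiv b\equiv1\pmod{m!},\qquad b-a\ge2h_{n-1}.$$
Let $C_n=\{0=c_0<\dots<c_{2s}\}$ have its first $s$ gaps equal to $a$ and its last $s$ gaps equal to $b$. Put $h_{n+1}=c_{2s}+h_n$. Stage $n-1$ is random, so
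$$sh_{n-1}/h_n\le4^{-n}.\tag{3}$$

At every stage $h_{n+1}/(r_nh_n)=1+O(4^{-n})$. We obtain a rank-one transformation of a probability space, with $1-\mu(X_n)=O(4^{-n})$ and $h_{n-1}/h_n=O(4^{-n})$.

## 4. The operators $P_\xi$

For an operator $Q$, write $Q^+=Q$ and $Q^-=Q^*$. The letter $\sigma$ denotes a sign.

**Lemma 2.** *If $n$ is a random stage with law $\theta$, then for every integer $r$,*
$$\Big\|\Delta_{r+\sigma g_n}-\sum_\omega\theta(\omega)\Delta_{r+\sigma\omega}\Big\|_n=O(4^{-n}+|r|/h_n).$$

*Proof.* Put $\Gamma=\sum_\omega\theta(\omega)\Delta_{n,r+\sigma\omega}$. The pairs $(c_{q,i},c_{q,i+1})$ give
$$\bar u_n(\sigma(g_n-\omega))\ge(1-4^{-n})\theta(\omega).$$
By (1) and (2), $\Delta_{r+\sigma g_n}$ dominates $\Gamma$ on $n$-rectangles, up to total error $O(4^{-n})$. The other measure in the statement also dominates $\Gamma$.

Both measures give $X_n\times X_n$ mass at most $\mu(X_n)$, while $\Gamma$ gives it mass at least $\mu(X_n)-(|r|+2h_{n-1})/h_n$. So both are within the stated distance of $\Gamma$. ∎

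Fix signs $\sigma_1,\dots,\sigma_p$ and sequences $\xi_1,\dots,\xi_p\in\{0,1\}^{\mathbb N}$. Write $\xi|m$ for the first $m$ letters of $\xi$. Let $\Sigma_m=\sum_i\sigma_i\omega_i$, where the $\omega_i$ are independent with laws $\theta_{\xi_i|m}$.

**Lemma 3.** *Uniformly in the $\xi_i$ and in $|r|\le2h_{n_m}$,*
$$\|\mathbb E\Delta_{r+\Sigma_{m+1}}-\mathbb E\Delta_{r+\Sigma_m}\|_{n_m}=O_p(\varepsilon_m^3).$$

*Proof.* Outside an event of probability $O_p(\varepsilon_{m+1})=O_p(\varepsilon_m^3)$, we have $\Sigma_{m+1}=\sum_i\sigma_ig_{t_i}$ with distinct $t_i\in I_{\xi_i|(m+1)}$. Fix such indices.

Apply Lemma 2 to them in decreasing order. Each application replaces $g_{t_i}$ by a new independent variable with law $\theta_{\xi_i|m}$. When stage $t$ is treated, the other terms have total size $O_p(h_{t-1})$. The error is therefore $O_p(4^{-t})$, and $4^{-t}\le4^{-n_m}\le\varepsilon_m^3$. After $p$ applications we have $\mathbb E\Delta_{r+\Sigma_m}$. ∎

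Let $f$ be the indicator of a level, and let $m$ be large. Lemma 3 with $p=2$ and opposite signs gives
$$\|V_{\xi|(m+1)}f\|^2=\|V_{\xi|m}f\|^2+O(\varepsilon_m^3).$$
Taking $p=1$ and averaging over $-r$ with law $\theta_{\xi|m}$ gives
$$\langle V_{\xi|(m+1)}f,V_{\xi|m}f\rangle=\|V_{\xi|m}f\|^2+O(\varepsilon_m^3).$$
Hence $\|V_{\xi|(m+1)}f-V_{\xi|m}f\|=O(\varepsilon_m^{3/2})$. It follows that the strong limit
$$P_\xi=\lim_mV_{\xi|m}$$
exists uniformly in $\xi$, and that $\xi\mapsto P_\xi$ is strongly continuous. The same holds for the adjoints, because Laurent polynomials in $U$ are normal. The operators $P_\xi^\pm$ are Markov. They commute with each other and with every joining.

Call $J=U^jP_{\xi_1}^{\sigma_1}\cdots P_{\xi_p}^{\sigma_p}$ a *monomial*, and write $\nu_J$ for its joining. Strong convergence gives $\nu_J=\lim_m\mathbb E\Delta_{j+\Sigma_m}$. Sum the estimates of Lemma 3 from $m$ onwards, and use $\Delta_k(K_n=k)\ge\mu(X_n)-|k|/h_n$. This yields, uniformly in $S\subset\mathbb Z$,
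$$\nu_J(K_{n_m}\in S)=\mathbb P(j+\Sigma_m\in S)+O_{p,j}(\varepsilon_m^3).\tag{4}$$

**Lemma 4.** *Each $P=P_\xi$ satisfies $\nu_P(A\times A')>0$ whenever $\mu(A)\mu(A')>0$. Consequently $P$ and $P^*$ send nonzero nonnegative functions to almost everywhere positive functions.*

*Proof.* By ergodicity, choose $j\ge1$ such that $S=A\cap T^{-j}A'$ has positive measure. Let $N=n_m$ with $m$ large. There is a level $E$ of $X_N$ with $\mu(E\setminus S)\le\delta_m/h_N$, where $\delta_m\to0$.

By (4) and (U),
$$\nu_P(E\times T^jE)=\frac{\nu_P(K_N=j)}{h_N-j}\ge\frac{2^{-j-1}\varepsilon_m}{h_N}.$$
Since $\sum_\omega\theta_{\xi|m}(\omega)^2=O(\varepsilon_m^2)$, applying (4) to $P^*P$ gives
$$\|P1_E\|^2=\|P^*1_E\|^2=\frac{\nu_{P^*P}(K_N=0)}{h_N}=O(\varepsilon_m^2/h_N).$$
By Cauchy–Schwarz, the sets $(E\setminus S)\times T^jE$ and $E\times T^j(E\setminus S)$ both have $\nu_P$-measure $O(\varepsilon_m\sqrt{\delta_m}/h_N)$. For large $m$, the set $(E\cap S)\times T^j(E\cap S)$ therefore has positive measure. It lies in $A\times A'$. ∎

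## 5. Every unbounded sequence of offsets produces a factor $P_\xi^\pm$

**Lemma 5.** *Suppose $|k_l|\to\infty$, $|k_l|\le0.9h_{N_l}$ and $\Delta_{N_l,k_l}\to\lambda$. Then, as measures, $\lambda\ge cP_\xi^\sigma Z$ for some $c>0$, some $\xi,\sigma$ and some joining $Z$.*

*Proof.* Suppress $l$, and define $n$ by $0.9h_n<|k|\le0.9h_{n+1}$. Then $n\to\infty$ and $\Delta_{N,k}\ge\Delta_{n+1,k}$. For a measure $\zeta$, write
$$\zeta V_w^\sigma=\sum_\omega\theta_w(\omega)(\mathrm{Id}\times T^{\sigma\omega})_*\zeta.$$
This agrees with the product of the corresponding operators.

*Case 1: $n\in I_w$ is random.* Let $\theta=\theta_{w^-}$, and first suppose $k>0$. If $(q,i)<(q',i')$, then $c_{q',i'}-c_{q,i}+\omega_{q',i'}$ is independent of $\omega_{q',i'}$. Let $v$ be the sum of its laws over all such pairs, divided by $r_n$. Then
$$1_{t>0}\,\bar u_n(t)=\sum_\omega\theta(\omega)v(t+\omega).$$
Since $\theta$ is supported in $[1,h_n]$, the measure $v$ gives mass at most $5$ to any $4h_n$ consecutive integers.

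Put $\zeta=\sum_tv(t)\Delta_{n,k-t}$. Its marginals are at most $5\mu$, and it is $T\times T$-invariant up to $O(1/h_n)$ in total variation.

The terms with $t<0$ in (1) vanish. Also, $\Delta_{n,i+\omega}$ and $(\mathrm{Id}\times T^\omega)_*\Delta_{n,i}$ differ by at most $\omega/h_n$ in total variation, and both vanish unless $|i|<2h_n$. So (1) and (2) give
$$\|\Delta_{n+1,k}-\Delta_{n,k}-\zeta V_{w^-}^\sigma\|_n=O(4^{-n})\tag{5}$$
with $\sigma=+$. For $k<0$, evenness of $\bar u_n$ gives the same conclusion with $\sigma=-$ and $\zeta=\sum_tv(t)\Delta_{n,k+t}$.

In both cases, (5) shows that the mass of $\zeta$ is at least
$$1-|k|/h_{n+1}-(1-|k|/h_n)_+-o(1)\ge0.1-o(1).$$
All these estimates are uniform in $k$.

*Case 2: $n$ is a run stage.* Suppose $k>0$, the other sign being symmetric. Let $j$ be an integer nearest to $k/h_n$. Then $1\le j\le(0.9+o(1))r_n$. By (3), each of the $r_n-j$ numbers
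$$k'_i=k-(c_{i+j}-c_i)$$
has absolute value at most $0.6h_n$ when $n$ is large.

No value is taken by more than half of these numbers. Indeed, if $j>s$ they are all distinct. If $j\le s$, two values occur $s-j+1$ times each and the others occur once.

Distinct values differ by at least $b-a\ge2h_{n-1}$. So at least half of the $k'_i$ satisfy $|k'_i|>0.9h_{n-1}$. Keep those of the more frequent sign. By (1), $\Delta_{n+1,k}$ dominates, on $n$-rectangles, $0.02$ times an average of measures $\Delta_{n,k'}$, where the $k'$ have one sign and $0.9h_{n-1}<|k'|\le0.9h_n$. Case 1 applies to each of them at stage $n-1$, with the same operator $V^\sigma$. Average the resulting measures $\zeta$ and multiply by $0.02$.

*Passing to the limit.* In either case, on each fixed product of levels,
$$\Delta_{N_l,k_l}\ge\zeta_lV_{w_l}^{\sigma_l}-o(1),\qquad|w_l|\to\infty.$$
The $\zeta_l$ are asymptotically invariant, have marginals at most $5\mu$, and have masses bounded away from zero. Along a subsequence, $\zeta_l\to cZ$ with $c>0$ and $Z$ a joining. By compactness of $\{0,1\}^{\mathbb N}$ and the uniform convergence in Section 4, we may also assume that $V_{w_l}^{\sigma_l}\to P_\xi^\sigma$ strongly. Hence $\lambda\ge cZP_\xi^\sigma=cP_\xi^\sigma Z$. ∎

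## 6. Proof of Theorem A

**Part 1.** Suppose that $\mu(A\cap T^{-k_l}A')\to0$, where $|k_l|\to\infty$ and $\mu(A)\mu(A')>0$. Choose $N_l$ with $|k_l|\le0.9h_{N_l}$, and pass to a limit $\lambda$ of $\Delta_{N_l,k_l}$. Lemmas 5 and 4 give the contradiction
$$0=\lambda(A\times A')\ge c\langle P_\xi^\sigma Z1_{A'},1_A\rangle>0.$$
So $T$ is lightly mixing. In particular $\mu\otimes\mu$ is ergodic.

**Part 2: there are no other ergodic joinings.** Let $J$ be ergodic, and take $k_n$ from Lemma 1. If $(k_n)$ has a bounded subsequence, then $J=U^j$ for some $j$.

Otherwise Lemma 5 gives a joining $P_\xi^\sigma Z$ dominated by a multiple of $J$. Ergodicity gives $J=P_\xi^\sigma Z$. Decompose $Z$ into ergodic components. Since $J$ is extreme, $J=P_\xi^\sigma Z'$ for almost every component $Z'$. Thus we may take $Z$ ergodic and repeat the argument with $Z$.

If the process stops, $J$ is a monomial. Otherwise $J=J_pQ_1\cdots Q_p$ for every $p$, where $J_p$ is a joining and each $Q_i$ has the form $P_\xi^\sigma$. A subsequence of $(Q_i)$ converges strongly to some $Q$ of the same form. The $Q_i$ are commuting contractions, so
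$$\|Jf\|^2\le\|Q^tf\|^2=\langle(Q^*Q)^tf,f\rangle\quad\text{for every }t.$$

If $f$ is real and $Q^*Qf=f$, then $f(x)=f(y)$ almost surely for $\nu_{Q^*Q}$. By Lemma 4 this joining charges every product of two sets of positive measure, so $f$ is constant. The spectral theorem now gives $(Q^*Q)^tf\to0$ for every $f$ of mean zero. Hence $J$ is the product joining.

**Part 2: monomials are distinct and ergodic.** To an expression $J=U^j\prod_iP_{\xi_i}^{\sigma_i}$ associate the sets
$$S_m=\Big\{j+\sum_i\sigma_ig_{t_i}:\ t_i\in I_{\xi_i|m}\text{ distinct}\Big\}.$$
By (4), $\nu_J(K_{n_m}\in S_m)=1-O(\varepsilon_m)$. By Borel–Cantelli, $\nu_J$ is carried by
$$\Omega_J=\{K_{n_m}\in S_m\text{ for all large }m\}.$$

Fix two expressions. Since $g_t/g_{t-1}\to\infty$, for large $m$ an equality between elements of their sets $S_m$ forces equality of the integers $j$ and of the coefficient of every $g_t$. Their multisets $\{(\sigma_i,\xi_i|m)\}$ then agree. So expressions that differ by more than reordering have disjoint sets $\Omega_J$. Also $(\mu\otimes\mu)(\Omega_J)=0$, because $|S_m|/h_{n_m}\to0$.

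Almost every ergodic component of $\nu_J$ is carried by $\Omega_J$, and each is a monomial or the product. Almost every component therefore equals $\nu_J$. This proves part 2.

**Part 3.** Let $J$ be ergodic and not an off-diagonal. By part 2, $J^*J$ is ergodic and different from the identity. For bounded real $f,g$, put
$$\Phi_t=J(f\,U^tg),\qquad\Psi_t=Jf\cdot U^tJg.$$
Then
$$\begin{aligned}\|\Phi_t\|^2&=\int(f\otimes f)\cdot(g\otimes g)\circ(T\times T)^t\,d\nu_{J^*J},\\ \langle\Phi_t,\Psi_t\rangle&=\int(Jf\otimes f)\cdot(Jg\otimes g)\circ(T\times T)^t\,d\nu_J,\\ \|\Psi_t\|^2&=\int(Jf)^2\,U^t\big((Jg)^2\big)\,d\mu.\end{aligned}$$
All three measures are ergodic, so each sequence has Cesàro limit $\|Jf\|^2\|Jg\|^2$. Thus $\|\Phi_t-\Psi_t\|^2$ has Cesàro limit zero.

We have $Jf(x)=\mathbb E_{\nu_J}(f(y)\mid x)$, and functions of $x$ factor out of this conditional expectation. So we have verified the standard criterion for relative weak mixing over the first coordinate [F, Ch. 6]. The extension is nontrivial because $J^*J\ne I$. Apply the same argument to $J^*$ for the second coordinate.

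**Part 4.** Fix $q\ge2$ and a run stage $n=n_m$ with $m\ge q$. Put $F=\bigcup_{0\le i<q}T^{ia}B_{n+1}$. Since $\gcd(a,q)=1$, the sets
$$T^{ql}F,\qquad0\le l<\lfloor(s-q)a/q\rfloor,$$
are disjoint. They fill all but a proportion $O(q/s)$ of the first $sa$ levels of $X_{n+1}$. Each lies in a single level of $X_n$ or is disjoint from $X_n$.

The next $sb$ levels give a second $T^q$-tower in the same way. As $m\to\infty$, unions of levels of these two towers approximate every measurable set. So $T^q$ has rank at most two.

The lower bound is an observation of Lemańczyk recorded in [CR]. By King's weak closure theorem [K1], every automorphism commuting with a rank-one map is a weak limit of its powers. If $T^q$ had rank one, we would get $T^{qk_l-1}\to\mathrm{Id}$ with nonzero exponents. This contradicts light mixing. ∎

## 7. Proof of Theorem B

Only the notation of Section 2 is retained.

### 7.1. An array

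Let $z_{-1},\dots,z_{M-1}\in\mathbb Z/3$ be a proper colouring, meaning $z_a\ne z_{a-1}$. For $0\le a<M$ put
$$\pi(0,a)=z_a,\qquad\pi(1,a)=-z_a-z_{a-1},\qquad\pi(2,a)=z_{a-1}.$$
Give the index $iM+a\in[0,3M)$ the *label* $(i,\pi(i,a))$.

Distinct cells in a column ($a$ constant) or in a diagonal ($a-i$ constant) have labels that differ in both coordinates. The corresponding index differences form the set
$$G(M)=\{\pm M,\pm2M,\pm(M+1),\pm2(M+1)\}.$$

**Lemma 6.** *There is $\beta>0$ such that, for every large $M$, some proper colouring has the following property. If $|t|\le2.97M$ and $t\notin G(M)$, then for at least $\beta M$ indices $p$, the labels of $p$ and $p+t$ agree in some coordinate.*

*Proof.* Colour the even positions independently and uniformly. Then colour each odd position independently and uniformly among the colours its neighbours allow. Every proper partial colouring of $\mathbb Z$ extends to a proper colouring. So any proper prescription at three or fewer positions has probability at least $3^{-9}$.

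By symmetry take $t\ge0$, and write $t=jM+d$ with $j\in\{0,1,2\}$ and $|d|\le0.97M$. There are at least $0.03M$ pairs of cells $(0,a),(j,a+d)$.

- If $j=0$, their first coordinates agree.
- If $j=1$, then $d\notin\{0,1\}$. Their second coordinates agree when the three distinct positions $a,a+d-1,a+d$ have distinct colours.
- If $j=2$, then $d\notin\{0,2\}$. Their second coordinates agree when the non-adjacent positions $a,a+d-1$ have the same colour.

The expected number of agreements is thus at least $0.03\cdot3^{-9}M$. Each of the $O(M)$ underlying independent choices affects boundedly many pairs. McDiarmid's inequality and a union bound over $t$ finish the proof. ∎

### 7.2. The transformation

Let $M_n=2^nM_0$ with $M_0$ large, and put
$$e_1=1,\qquad e_{n+1}=6M_n(M_n+1)e_n+1,\qquad h_n=3M_ne_n,\qquad G_n=e_nG(M_n).$$
At stage $n$, abbreviate $M=M_n$, $e=e_n$ and $H=3M(M+1)$.

An *$n$-tile* with label $(u,v)\in(\mathbb Z/3)^2$ is a block of $e_{n+1}=2He+1$ levels. It consists of two halves of length $He$, separated by one *middle spacer*. Positions in a half are counted from its beginning.

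- The first half has *type $M$*. It contains a copy of the $n$-tower starting at each position congruent to $uMe$ modulo $3Me$ at which a whole copy fits.
- The second half has *type $M+1$*. It contains a copy starting at each position congruent to $v(M+1)e$ modulo $3(M+1)e$ at which a whole copy fits.

All other levels are spacers. They form a proportion $O(1/M)$ of the tile.

The $(n+1)$-tower is the concatenation of $3M_{n+1}$ such tiles, labelled by Lemma 6 with parameter $M_{n+1}$. This defines a rank-one transformation with $1-\mu(X_n)=O(2^{-n})$.

**Weak mixing.** Let $\zeta$ be an eigenvalue. If $\Delta_{k_n}(K_n=0)\ge1/5$ for large $n$, then approximating an eigenfunction by functions of $\ell_n$ gives $\zeta^{k_n}\to1$.

This applies to $k_n=e_{n+1}$, because consecutive tiles in a row of the array have identical first halves. It also applies to $k_n=3M_ne_nj_n$ for any $0\le j_n\le M_n/2$, by periodicity within first halves. The number $e_{n+1}-1$ is a sum of five numbers of the latter form. Hence $\zeta=1$.

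### 7.3. The joining

Suppose $K_{n+1}=k\in G_{n+1}$. Then $x$ and $y$ occupy the same position in two $n$-tiles. Apart from $O(1)$ of the at least $M_{n+1}-2$ possible pairs of tiles, these lie in a common column or diagonal. Their labels then differ in both coordinates.

If also $x,y\in X_n$ and their halves have type $R$, then $K_n\equiv\pm Re\pmod{3Re}$. Since $|K_n|<3Me$, this gives $K_n\in G_n$. Thus, under (U),
$$\mathbb P(K_n\in G_n\mid K_{n+1}=k)=1-O(2^{-n})\qquad(k\in G_{n+1}).\tag{6}$$

Put $\lambda_N=\Delta_{N,h_N/3}+\Delta_{N,-2h_N/3}$. These measures have marginals $\mu|_{X_N}$, are asymptotically invariant, and are carried by $\{K_N\in G_N\}$. By (1), they satisfy (U) for all $n\le N$.

Iterating (6), any limit joining gives $\{K_n\in G_n\}$ measure $1-O(2^{-n})$. Borel–Cantelli and ergodic decomposition now give an ergodic joining $\nu$ such that
$$K_n\in G_n\text{ for all large }n,\quad\nu\text{-almost surely}.\tag{7}$$

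### 7.4. Separation from the off-diagonals

For $n\ge2$ define
$$A_n=\{K_n\equiv0\bmod e_n\},\qquad E_n=\{K_n=0\}\cup\{K_n\equiv\pm1\bmod e_n\}.$$
Suppose $x,y\in X_n$ and $K_{n+1}\equiv\delta\pmod{e_{n+1}}$, with $|\delta|\le He$. Apart from the middle spacers, all lengths in a tile are multiples of $e$. Therefore
$$K_n\equiv\delta\ \text{ or }\ \delta-\operatorname{sgn}\delta\pmod e.\tag{8}$$
The second alternative occurs only when the displacement by $\delta$ jumps over a middle spacer, which is impossible for $|\delta|\le1$. In particular,
$$E_{n+1}\cap(X_n\times X_n)\subset E_n.$$

For a joining $\lambda$, put $a_n=\lambda(E_n\setminus E_{n+1})$. The inclusion gives $\lambda(E_{n+1}\setminus E_n)=O(2^{-n})$, so telescoping yields
$$\sum_{n\ge m}a_n\le\lambda(E_m)+O(2^{-m}).\tag{9}$$

**Lemma 7.** *There is a constant $C$ such that, for all large $n$ and every joining $\lambda$,*
$$\lambda(A_n\setminus A_{n+1})\le C(a_n+a_{n-1}+2^{-n}).$$

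*Proof.* Call a $T\times T$-orbit segment a *passage* if its first coordinate runs once through an $n$-tile. Passages partition $X_{n+1}\times X$. By invariance, bounds on time proportions within passages integrate to bounds on $\lambda$.

Discard the passages during which $y$ does not stay in a single traversal of the $(n+1)$-tower. At every point of such a passage, $y$ is outside $X_{n+1}$ or within $e_{n+1}$ levels of one of its ends. So the discarded measure is $O(2^{-n})$.

On each remaining passage $K_{n+1}$ is constant. Let $\delta$ be its residue as in (8). Let $W$ be the union of those remaining passages that meet $A_n\setminus A_{n+1}$. By (8), they satisfy $|\delta|\ge2$, and on them $K_n\equiv0$ or $\pm1\pmod e$ wherever $K_n$ is defined. In particular $W\cap E_{n+1}=\varnothing$.

*Claim: on each passage in $W$, we have $K_n\in G_n$ for a proportion at most $0.9+o(1)$ of the time.*

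First suppose $|\delta|\ge He/10$. For a proportion at least $0.1-o(1)$ of the passage, forming two time intervals, $x$ and $y$ lie in halves of different types $R$ and $R'$. On each interval their positions within these halves differ by a constant. For $K_n\in G_n$ to occur, this constant must equal $de$ for an integer $d$.

Let $s\in[0,H)$ be the position of $x$ in its half, divided by $e$ and rounded down. Where $K_n$ is defined,
$$K_n/e=((s+d)\bmod R')-(s\bmod R)+i'R'-iR$$
for some $i,i'\in\{0,1,2\}$. Thus $K_n\in G_n$ confines the difference of the two residues to $O(1)$ values. By the Chinese remainder theorem, this allows only $O(M)$ of the $H$ values of $s$. The claim follows in this case.

Now suppose $|\delta|<He/10$. For each type $R$, there is a time interval, of proportion at least $0.45-o(1)$, during which both points lie in halves of type $R$ at positions differing by $\delta$. If $e\nmid\delta$, then $K_n\in G_n$ never holds there, and the claim follows.

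Otherwise $0<|\delta/e|<M(M+1)$, so we can choose $R\in\{M,M+1\}$ not dividing $\delta/e$. Let $R'$ be the other type. On the interval for $R$, the only possible values of $K_n/e$ are $\kappa$ and $\kappa-3R$, for some fixed $\kappa\in(0,3R)$ not divisible by $R$.

These two values cannot both belong to $G(M)$, since that would give $3R\in\{2R',3R',4R'\}$. A value in $G(M)$ has absolute value at least $M$, so it occurs at most $2Me$ times in each period of length $3Re$. Hence $K_n\in G_n$ fails on a proportion at least $0.15-o(1)$ of the passage. This proves the claim.

On each passage in $W$, the offset $K_n$ is undefined for a proportion $o(1)$ of the time. It exceeds $0.99h_n$ in absolute value for a proportion at most $0.02+o(1)$. Put
$$Y_n=\{K_n\in e_n\mathbb Z\setminus(G_n\cup\{0\}),\ |K_n|\le0.99h_n\}.$$
The claim gives
$$\lambda(W)/20\le\lambda(W\cap E_n)+\lambda(Y_n)\le a_n+\lambda(Y_n).$$

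Finally, condition on a value of $K_n$ allowed in $Y_n$. The points occupy the same position in two $(n-1)$-tiles. By (U) and Lemma 6, with probability at least $\beta/3$ these tiles have an identical half. With further conditional probability at least $1/2-o(1)$, the points lie in that half and in $X_{n-1}$, and then $K_{n-1}=0$.

Since $Y_n\cap E_n=\varnothing$, we get $a_{n-1}\ge(\beta/10)\lambda(Y_n)$. Together with $\lambda(A_n\setminus A_{n+1})\le\lambda(W)+O(2^{-n})$, this proves the lemma. ∎

For $k\ne0$ we have $\Delta_k(K_n=k)\to1$, and so $\Delta_k(A_n)\to0$. Sum Lemma 7 over $n\ge m$ and use (9). For all large $m$, with a constant $C'$ independent of $k$ and $m$, we obtain
$$\Delta_k(A_m)\le C'\big(\Delta_k(E_{m-1})+2^{-m}\big).\tag{10}$$
Taking $C'\ge2$, this also holds for $k=0$.

The sets $A_m$ and $E_{m-1}$ are finite unions of rectangles. So (10) holds for every joining in the closed convex hull of the off-diagonals. But (7) gives $\nu(A_m)\to1$ and $\nu(E_{m-1})\to0$. Hence $\nu$ lies outside that hull. ∎
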